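\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\D{\mathbb D}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\cD{\overline{\mathbb D}{}^2}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\re{\operatorname{Re}}

\title{The Corona Theorem Fails on the Bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32A38 (Primary), 30H80, 46J15, 47A57 (Secondary)}
\keywords{corona problem, bidisc, distinguished variety, Hardy martingale}

\begin{document}

\begin{abstract}
This article constructs bounded holomorphic functions $f_1,f_2$ on the
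bidisc such that $|f_1|+|f_2|$ is bounded below, yet $f_1g_1+f_2g_2=1$
has no bounded holomorphic solution. Thus the corona theorem fails on
every polydisc of dimension at least two. The Szeg\H o kernel cannot
detect the failure. As in the commutant lifting theorem
of McCullough and Sultanic \cite{MS}, we work with a distinguished model
space that is not tied to the coordinate functions. Its measure is built
from a distinguished variety and from pairs of inner functions. A
martingale driven by this measure forces solutions to take equal values
at prescribed points, with no increase in norm, and repeating the
procedure contradicts Hartogs' phenomenon.
\end{abstract}

\maketitle

\section{Introduction}

Carleson's corona theorem \cite{Car} says that if
$f_1,\dots,f_n\in H^\infty(\D)$ and $\sum|f_j|$ is bounded below, then
the $f_j$ generate the unit ideal. Whether this remains true on the
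polydisc is a long-standing problem; see \cite{DKSTW} for its history.

Counterexamples are known on specially constructed spaces. Cole found one
on a Riemann surface (see \cite{Gam2}), and Sibony \cite{Sib} and
Forn\ae ss and Sibony \cite{FS} found them on smooth pseudoconvex
domains. On the polydisc the known results point the other way. The
Bezout equation has solutions in $H^p$ for every finite $p$, by work of
Chang \cite{Ch} and Lin \cite{Lin}, extended by Treil and Wick \cite{TW}.

The corona problem is also a problem of commutant lifting type. By the
Toeplitz corona theorems of Ball and Trent \cite{BT} and Agler and
McCarthy \cite{AM1}, a bounded solution on the bidisc exists exactly when
a certain Agler decomposition does. Equivalently, by Amar \cite{Am} and
Trent and Wick \cite{TrW}, an $L^2$ estimate must hold uniformly over a
whole family of model spaces. In the lifting theorem of Ball, Li,
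Timotin and Trent \cite{BLTT} the model is the Hardy space attached to
the coordinates. McCullough and Sultanic \cite{MS} separate the two
roles: on the annulus, a continuum of inner functions serves as test
functions, and the model is a single kernel singled out for its special
properties.

In this article we answer the corona question for
the polydisc in the negative. We know of no earlier counterexample on a
polydisc. We do not invoke the lifting theorem of \cite{MS}; what we share
with it is the use of a distinguished model. Ours is $H^2(\nu)$ for a
singular measure $\nu$ on the torus, made from families of inner
functions and a distinguished variety in the sense of \cite{AM2}. In this
space the corona data are almost constant, while the differences of
certain point evaluations are bounded functionals.

Several ideas are borrowed. Making a solution descend to a space on
which it cannot exist is the principle of Cole's example, and Hartogs'
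phenomenon is the obstruction in Sibony's. Realizing martingales by
lacunary substitution goes back to Bourgain \cite{Bou}, and ours are
two-variable versions of the Hardy martingales of Garling \cite{Gar}.
Holomorphic cutoffs with values in a thin ellipse are a standard device
of Bishop's peak interpolation theory.

Section \ref{sec:prelim} states the results and Section
\ref{sec:uniform} reduces to a uniform bound. Sections \ref{sec:measure}
and \ref{sec:martingale} contain the two main constructions. The proofs
are completed in Sections \ref{sec:gluing} and \ref{sec:proof}. Details
on some auxiliary functions and curves occupy the last two sections.

\section{Preliminaries and Main Result}\label{sec:prelim}

Let $\HH$ denote the right half-plane. On $\C^2$, $|x|$ is the Euclidean
norm and $x\cdot y=x_1y_1+x_2y_2$. Let $\cO$ be the set of functions,
scalar or $\C^2$-valued, that are holomorphic near $\cD$. Let $A(\D^2)$
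be the set of those continuous on $\cD$ and holomorphic inside. Powers
and products of points of $\C^2$ are taken coordinatewise, and $d\zeta$
is Haar measure on $\T^2$. A probability measure $\nu$ on $\T^2$
\emph{represents} $o\in\D^2$ if $\int G\,d\nu=G(o)$ for $G\in A(\D^2)$.

\subsection{The target}
For $x\in\C^2$ put
\[
 \varrho(x)=\min\{\max(|x_1|,9|x_2|),\ \max(9|x_1|,|x_2|)\},
 \qquad Y_t=\{\varrho<t\}.
\]
Then $\varrho(\lambda x)=|\lambda|\varrho(x)$ and
$|\varrho(x)-\varrho(y)|\le9|x-y|$. So $Y_t$ is a bounded balanced
domain; it is not convex. Fix $p=(\frac14,\frac14)$, for which
$\varrho(p)=\frac94$.

A \emph{solution} for a holomorphic $F:\D^2\to\C^2$ is a holomorphic
$G:\D^2\to\C^2$ with $G\cdot(F-p)=1$. We shall refute, for every $M$, the
statement
\begin{itemize}
\item[(U$_M$)] every holomorphic $F:\D^2\to Y_2$ has a solution with
$|G|\le M$.
\end{itemize}

\subsection{Leads and bundles}
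\begin{definition}\rm
A \emph{lead} is a holomorphic map $\varphi=(\varphi_1,\varphi_2):
\HH\to\D^2$ that extends holomorphically across $0$ and has
$\varphi(i\tau)\in\T^2$ for almost every real $\tau$. Its \emph{port} is
$\varphi(0)\in\T^2$ and its \emph{tip} is $x_\varphi=\varphi(1)$.

A \emph{bundle} $\cB$ is a finite family of leads with weights
$w_\varphi>0$ of sum one. Bundles are \emph{independent} if ports
belonging to different bundles have different first coordinates and
different second coordinates.
\end{definition}

For $F\in\cO$, $c\in\C^2$ and $G:\D^2\to\C^2$, define the \emph{energy}
and the \emph{dispersion} by
\begin{align*}
 \cE(F,c,\cB)&=\sum_{\varphi\in\cB}w_\varphi
   \int_\R|F(\varphi(i\tau))-c|^2\,\frac{d\tau}{\tau^2},\\
 Q(G,\cB)&=\min_{a\in\C^2}\sum_{\varphi\in\cB}w_\varphi|G(x_\varphi)-a|^2.
\end{align*}
The energy is finite exactly when $F=c$ at every port of $\cB$.

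\begin{remark}\rm\label{rem:limits}
Suppose the functions $u_n(\tau)=F_n(\varphi_n(i\tau))-c$ converge almost
everywhere and satisfy $|u_n(\tau)|\le C\min(1,|\tau|)$. Then the
energy integrals converge, by dominated convergence. The bound holds if
the $F_n$ are uniformly bounded and the functions $F_n\circ\varphi_n-c$
vanish at $0$ and are holomorphic and uniformly bounded on a fixed disc
about $0$.

If $F_n\to F$ at finitely many given points, we can make $F_n=F$ there by
adding polynomials of bounded degree that tend to zero. We call this
\emph{restoring the values}.
\end{remark}

\subsection{The main result}
\begin{theorem}\label{thm:main}
There are $f_1,f_2\in H^\infty(\D^2)$ with $|f_1|+|f_2|\ge\frac1{180}$
on $\D^2$ such that no $g_1,g_2\in H^\infty(\D^2)$ satisfy
$f_1g_1+f_2g_2=1$.
\end{theorem}

\begin{remark}\rm
Regarded as functions of $d\ge2$ variables, $f_1,f_2$ are a
counterexample on $\D^d$. Hence $\D^d$ is not dense in the maximal ideal
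space of $H^\infty(\D^d)$. By \cite{BT,AM1}, the kernel
$f_1(z)\overline{f_1(w)}+f_2(z)\overline{f_2(w)}-\eta$ has no Agler
decomposition for any $\eta>0$.
\end{remark}

Most of the work goes into the following statement. It is essential that
$\delta$ depends neither on $F$ nor on the bundles.

\begin{theorem}\label{thm:gluing}
Assume {\rm(U$_M$)}. Let $c_1,\dots,c_J\in Y_2$ be distinct, $0<t<2$ and
$\epsilon>0$. There is a $\delta>0$ with the following property. If
$F\in\cO$, $F(\cD)\subset Y_t$, and $\cB_1,\dots,\cB_J$ are independent
bundles with $\cE(F,c_j,\cB_j)<\delta$ for each $j$, then $F$ has a
solution $G$ such that
\[
 |G|\le M+\epsilon,\qquad Q(G,\cB_j)\le\epsilon\quad(1\le j\le J).
\]
\end{theorem}

\section{Uniformity of the Solutions}\label{sec:uniform}

The following is a reduction of the kind introduced by Gamelin
\cite{Gam1}.

\begin{lemma}\label{lem:uniform}
If every holomorphic $F:\D^2\to Y_{11/5}$ has a bounded solution, then
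{\rm(U$_M$)} holds for some $M$.
\end{lemma}

\begin{proof}
Suppose that, for each $n$, $F_n:\D^2\to Y_2$ has no solution bounded by
$n$. Let $(F^{(m)})$ be a list in which each $F_n$ occurs infinitely
often. Identify the first factor of $\D^2$ with $\HH$ and put
\[
 \lambda_m(s)=\frac{s}{(s+1/m)(1+s/m)}.
\]
Then $|\lambda_m(s)|\le\min(1,m|s|,m/|s|)$, and $\lambda_m\to1$ locally
uniformly. Choose $T_m>0$ increasing so fast that
\begin{itemize}
\item[(a)] for each $s$, the numbers $|\lambda_m(s/T_m)|$, with a largest
one removed, have sum less than $1/200$; and
\item[(b)] $\sum_{l\ne m}|\lambda_l(T_ms/T_l)|\to0$ locally uniformly as
$m\to\infty$.
\end{itemize}
Let $F(s,z_2)=\sum_m\lambda_m(s/T_m)F^{(m)}(s/T_m,z_2)$. By (a),
$\varrho(F)\le2+9\cdot2\sqrt2/200<11/5$, so $F$ has a bounded solution
$G$. Let $m\to\infty$ through indices with $F^{(m)}=F_n$. By (b), any
normal limit of $G(T_ms,z_2)$ is a solution for $F_n$. It is bounded by
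$\sup|G|$, a contradiction for large $n$.
\end{proof}

\section{A Distinguished Measure}\label{sec:measure}

In this section the leads of one bundle are joined by a curve on which
the data are made constant. Item (iv) below says that the functionals
$G\mapsto G(x_\varphi)-G(o)$ are jointly bounded on $H^2(\nu)$. The
number $m$ may be extremely small, but it also appears in (iii).

\begin{proposition}\label{prop:measure}
Let $F\in\cO$ with $F(\cD)\subset Y_t$. Let $\cB_0,\dots,\cB_J$ be
independent bundles with $\cE(F,c_j,\cB_j)<\delta$ for each $j$. Given a
compact $K\subset\D^2$ and $\eta>0$, there are $\hat F\in\cO$, a point
$o\in\D^2$, a measure $\nu$ representing $o$, a number $0<m\le1$, and
bundles $\hat\cB_1,\dots,\hat\cB_J$ such that:
\begin{itemize}
\item[(i)] $\hat F(\cD)\subset Y_t$, $|\hat F-F|<\eta$ on $K$, and
$\hat F(z)=c_0$ whenever $z_1=o_1$ or $z_2=o_2$;
\item[(ii)] for $j\ge1$, $\cE(\hat F,c_j,\hat\cB_j)<\delta$, and
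$\hat\cB_j$ arises from $\cB_j$ by replacing each $\varphi$ with a lead
$\hat\varphi$ of the same port and weight, such that
$|x_{\hat\varphi}-x_\varphi|<\eta$ and $\hat\varphi_i$ omits the value
$o_i$, $i=1,2$;
\item[(iii)] $\int|\hat F-c_0|^2\,d\nu<m\delta$; and
\item[(iv)] $m\,Q(G,\cB_0)\le\int|G-G(o)|^2\,d\nu$ for all
$G\in A(\D^2)$.
\end{itemize}
\end{proposition}

The proof occupies the rest of this section. Write $c=c_0$. Let $E$ be
the set of ports of $\cB_0$ and $Z_1,Z_2\subset\T$ its coordinate
projections. By independence, a port $e$ of $\cB_j$, $j\ge1$, has
$e_1\notin Z_1$ and $e_2\notin Z_2$. Put
\begin{equation}\label{eq:h}
 h_i(z_i)=\sum_{\zeta\in Z_i}\frac{\zeta+z_i}{\zeta-z_i},\qquad
 a_i=\frac1{1+h_i}.
\end{equation}
Each $a_i$ is holomorphic near $\overline\D$. Its zeros there are simple
and form the set $Z_i$.

\subsection{A homotopy}
By Lemma \ref{lem:peak} there is a $P\in\cO$ with $P=1$ on $E$ and
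$|P|<1$ elsewhere on $\cD$. Join the four maps $F,\ PF,\ Pc,\ c$, in this
order, by line segments. Every map on this path equals $c$ on $E$. The
maps on the first and third segments send $\cD$ into $Y_t$, because
$Y_t$ is balanced. So do those on the middle segment once $P$ is replaced
by a high power, because $F$ is close to $c$ near $E$ and $P$ is close to
$0$ elsewhere.

Parametrize the path backwards by $[0,1]$ and approximate it by a
Bernstein polynomial. This gives a polynomial $\Phi(z,\lambda)$ in
$\lambda$, with coefficients in $\cO$, such that
\[
 \Phi(z,0)=c,\quad \Phi(z,1)=F(z),\quad \Phi(e,\lambda)=c\ \ (e\in E),
 \quad \Phi(\cD\times[0,1])\subset Y_t.
\]

\subsection{Making the data constant on a grid}
Let $\lambda_{1,n},\lambda_{2,n}$ be the cutoffs of Lemma
\ref{lem:cutoff} for $Z_1,Z_2$, and consider
\[
 F_n(z)=\Phi\big(z,\lambda_{1,n}(z_1)\lambda_{2,n}(z_2)\big).
\]
For large $n$, $F_n(\cD)$ lies in a fixed compact subset of $Y_t$, and
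$F_n-c$ is divisible in $\cO$ by $(a_1a_2)^2$. Moreover $F_n\to F$
uniformly near each point of $\cD$ with $z_1\notin Z_1$ and
$z_2\notin Z_2$. Restore the values at the ports of $\cB_1,\dots,\cB_J$,
using polynomials multiplied by $(a_1a_2)^2$.

The components of a lead are nonconstant, so their boundary values avoid
$Z_1$ and $Z_2$ almost everywhere. For $e\in E$ we have
$|F_n(z)-c|\le C|z-e|$ on $\cD$ uniformly in $n$, since
$\Phi(e,\cdot)=c$. Thus Remark \ref{rem:limits} applies to every bundle,
and all the energies converge to those of $F$. Fixing a large $n$, we
obtain
\[
 F^*=c+(a_1a_2)^2H,\qquad H\in\cO,
\]
with $F^*(\cD)\subset Y_t$, $|F^*-F|<\eta/2$ on $K$, and
$\cE(F^*,c_j,\cB_j)<\delta$ for $0\le j\le J$.

\subsection{Making the data constant on a curve}
For large $T>0$ let
\[
 \Xi_T=\Big(a_1-\frac{1-a_1}T\Big)\Big(a_2-\frac{1-a_2}T\Big)
 \Big(a_1a_2-\frac{(1-a_1)(1-a_2)}{T^2}\Big).
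\]
This function vanishes where $h_1=T$, where $h_2=T$, and on the curve
\[
 \Gamma_T=\{z\in\D^2:h_1(z_1)h_2(z_2)=T^2\}.
\]
Also $\Xi_T=(a_1a_2)^2+O(1/T)$ on a fixed neighborhood of $\cD$. Define
\[
 \hat F=c+\Xi_T\,(H+R_T),
\]
where the polynomial $R_T=O(1/T)$, of bounded degree, restores the values
at the ports of $\cB_1,\dots,\cB_J$. Then $\hat F=F^*+O(1/T)$ on a fixed
neighborhood of $\cD$.

Fix $\zeta_i\in Z_i$. Lemma \ref{lem:curve} provides $o\in\Gamma_T$ with
$h_1(o_1)=h_2(o_2)=T$ and $o\to(\zeta_1,\zeta_2)$ as $T\to\infty$. Item
(i) holds for large $T$.

\subsection{The measure}
By Lemma \ref{lem:curve}, $\overline{\Gamma_T}$ is a connected compact
bordered Riemann surface with boundary in $\T^2$. Let $\mu_x$ be its
harmonic measure at $x$. By the same lemma, each $\varphi\in\cB_0$ has a
point $\xi_\varphi=(b_\varphi+o(1))/T$, with $b_\varphi>0$, such that
$\varphi(\xi_\varphi)\in\Gamma_T$. Harnack's inequality gives an
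$m\in(0,1]$, depending on $T$, for which
\[
 \nu_0=\mu_o-\sum_{\varphi\in\cB_0}
 \frac{\pi mw_\varphi}{\re\xi_\varphi}\,\mu_{\varphi(\xi_\varphi)}\ge0.
\]
Define
\[
 \nu=\nu_0+m\sum_{\varphi\in\cB_0}w_\varphi\,
 \varphi_*\Big(\frac{d\tau}{|i\tau-\xi_\varphi|^2}\Big),
\]
where $\varphi_*$ is the push-forward by $\tau\mapsto\varphi(i\tau)$.
By the Poisson formula on $\HH$, the measures added and subtracted have
the same integrals against $A(\D^2)$. So $\nu$ represents $o$.

For large $T$ we have $|\xi_\varphi|\le1$, hence
$|i\tau-\xi_\varphi|^2\le\pi(1+\tau^2)$. Therefore
\[
 |G(x_\varphi)-G(o)|^2
 \le\int|G(\varphi(i\tau))-G(o)|^2\frac{d\tau}{\pi(1+\tau^2)}
 \le\int\frac{|G(\varphi(i\tau))-G(o)|^2}{|i\tau-\xi_\varphi|^2}\,d\tau,
\]
which proves (iv).

For (iii), note that $\hat F=c$ on the support of $\nu_0$. Further,
$|i\tau-\xi_\varphi|\ge|\tau|\cos(\arg\xi_\varphi)=(1-o(1))|\tau|$, and
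$\int|i\tau-\xi_\varphi|^{-2}d\tau=O(T)$. Minkowski's inequality gives
\[
 \Big(\frac1m\int|\hat F-c|^2d\nu\Big)^{1/2}
 \le(1+o(1))\,\cE(F^*,c,\cB_0)^{1/2}+O(T^{-1})\,O(T^{1/2}).
\]
So (iii) holds for large $T$.

\subsection{Adjusting the other leads}
Let $\varphi\in\cB_j$, $j\ge1$, have port $e$, and fix $i\in\{1,2\}$.
Use the coordinate $v=(e_i+z_i)/(e_i-z_i)\in\HH$, and write
$v(o_i)=\alpha+i\beta$. As $T\to\infty$, $\alpha\to0$ and $i\beta$ tends
to the finite point $v(\zeta_i)$. The map
\[
 v\mapsto i\beta+\alpha\coth\frac{\alpha}{v-i\beta}
\]
sends $\HH$ into $\HH\setminus\{\alpha+i\beta\}$, has imaginary boundary
values almost everywhere, and fixes $\infty$. As $T\to\infty$ it tends to
the identity, locally uniformly on the Riemann sphere minus $v(\zeta_i)$.

Let $\hat\varphi_i$ be $\varphi_i$ followed by the corresponding self-map
of $\D$. Then $\hat\varphi$ is a lead with port $e$, and $\hat\varphi_i$
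omits $o_i$. Moreover $\hat\varphi\to\varphi$ at $1$, almost everywhere
on $i\R$, and uniformly on a fixed disc about $0$. By Remark
\ref{rem:limits}, (ii) holds for large $T$. This proves Proposition
\ref{prop:measure}.\qed

\section{The Martingale and its Realization}\label{sec:martingale}

\begin{proposition}\label{prop:martingale}
Assume {\rm(U$_M$)} and that Theorem \ref{thm:gluing} holds for $J$
bundles. Let $c_0,\dots,c_J\in Y_2$ be distinct, $0<t<2$ and
$\epsilon>0$. There is a $\delta>0$ with the following property. Suppose
\begin{itemize}
\item[(i)] $F\in\cO$, $F(\cD)\subset Y_t$, and $F=c_0$ on both coordinate
axes;
\item[(ii)] $\cB_1,\dots,\cB_J$ are independent bundles whose leads have
zero-free components, and $\cE(F,c_j,\cB_j)<\delta$; and
\item[(iii)] $\nu$ represents $0$, $0<m\le1$, and
$\int|F-c_0|^2d\nu<m\delta$.
\end{itemize}
Then there is a polynomial map $G$ with $|G|\le M+\epsilon$ and
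$|G\cdot(F-p)-1|\le\epsilon$ on $\cD$, such that
\[
 Q(G,\cB_j)\le\epsilon\quad(1\le j\le J),\qquad
 \int|G-G(0)|^2\,d\nu\le m\epsilon.
\]
\end{proposition}

The proof occupies the rest of this section. Write $c=c_0$. The letter
$C$ denotes constants that depend only on $M$ and $c_0,\dots,c_J$. Fix
$t<t'<2$ and let $\sigma=\min_{j\ge1}|c_j-c|$, with $\sigma=1$ if $J=0$.

The parameters are chosen in the following order. First come
$\epsilon_1\in(0,\frac12)$, $d\in(0,\sigma/6)$ and $\Lambda\ge1$. They
are such that $C(\epsilon_1+d+1/\Lambda)\le\epsilon$ and $Cd<t'-t$ for
the constants appearing below. Let $\delta'$ be the number supplied by
Theorem \ref{thm:gluing} for $c_1,\dots,c_J,t',\epsilon_1$. Next choose
$\delta$ with
\begin{equation}\label{eq:delta}
 C\Lambda\delta/d^2\le\tfrac12,\qquad C\delta<\delta'.
\end{equation}
Only then are $F$, the bundles, $\nu$ and $m$ given. Put
$N=\lceil\Lambda/m\rceil$. Finally an integer $D$, and after it an integer
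$n$, are taken large.

\subsection{The martingale}
Fix a polynomial $L$ on $\C^2$ with $L(c)=1$ and $L(c_j)=0$ for $j\ge1$.
Fix a smooth $\chi:\C^2\to[0,1]$ with $\chi(b)=1$ for $|b-c|\le2d$ and
$\chi(b)=0$ for $|b-c|\ge3d$. Put $b_0=c$ and, for $1\le k\le N$,
\[
 b_k=F\big(\chi(b_{k-1})y_k\big)
 +(b_{k-1}-c)\,L\big(F(\chi(b_{k-1})y_k)\big).
\]
Thus $b_k$ is a smooth function of $y_1,\dots,y_{k-1}\in\T^2$ and
$y_k\in\cD$, holomorphic in $y_k$. By (i), $b_k=b_{k-1}$ if a coordinate
of $y_k$ is zero, or if $|b_{k-1}-c|\ge3d$. By induction, all values of
$b_k$ lie within $Cd$ of $F(\cD)$.

If $|b_{k-1}-c|\le2d$, then for $j\ge1$
\begin{equation}\label{eq:active}
\begin{gathered}
 |b_k-F(y_k)|\le Cd,\qquad |b_k-b_{k-1}|\le C|F(y_k)-c|,\\
 |b_N-c_j|\le C|b_k-c_j|\le C|F(y_k)-c_j|.
\end{gathered}
\end{equation}
To compare $b_N$ with $b_k$ here, note that $b_N=b_k$ when
$|b_k-c_j|<\sigma/2$, and that all the $b_k$ are bounded by $C$.

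Now let $y_1,\dots,y_N$ be independent with law $\nu$. Since $\nu$
represents $0$, $(b_k)$ is a martingale. Put
\[
 A_k=\{|b_i-c|\le d\text{ for all }i<k\},\qquad
 \pi_k=\mathbb P(A_k),\qquad S=\sum_{k=1}^N\pi_k.
\]
By \eqref{eq:active} and (iii), the sum $\sum_k1_{A_k}(b_k-b_{k-1})$ has
mean square at most $CNm\delta\le C\Lambda\delta$. Off $A_N$ its modulus
exceeds $d$. So \eqref{eq:delta} gives $\pi_k\ge\frac12$ for all $k$, and
\begin{equation}\label{eq:S}
 S\ge\frac N2\ge\frac{\Lambda}{2m}.
\end{equation}

\subsection{Realization on the bidisc}
Expand $b_N=\sum_\alpha B(\alpha)y^\alpha$ on $(\T^2)^N$, where
$\alpha=(\alpha_1,\dots,\alpha_N)$ and $\alpha_i\in\mathbb Z^2$. The
coefficients decay rapidly. The terms whose last nonzero index is
$\alpha_k$ add up to $b_k-b_{k-1}$, so for these both entries of
$\alpha_k$ are positive. Put
\[
 \gamma(\alpha)=\sum_in^i\alpha_i,\qquad
 \iota(\zeta)=(\zeta^n,\zeta^{n^2},\dots,\zeta^{n^N}),\qquad
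 F_n(z)=\sum_{\|\alpha\|_\infty\le\sqrt n}B(\alpha)z^{\gamma(\alpha)}.
\]
For large $n$, in each term with last nonzero index $\alpha_k$, both
entries of $\gamma(\alpha)$ are at least $n^k/2$. So $F_n$ is a
polynomial. For every $q$,
\begin{equation}\label{eq:approx}
 \|F_n-b_N\circ\iota\|_{C^1(\T^2)}=O(n^{-q}).
\end{equation}

We claim that, as $n\to\infty$, $F_n(\cD)$ lies within $o(1)$ of the set
of values of $b_0,\dots,b_N$. Given $z\in\cD$, write
$\min_i|z_i|=e^{-h}$. Let $k\le N$ be the largest positive index with
$hn^k\le\sqrt n$, and let $k=0$ if there is none. The terms with last
nonzero index beyond $k$ contribute $O(e^{-\sqrt n/2})$. For $i<k$, both
coordinates of $z^{n^i}$ have modulus $1-O(n^{-1/2})$; let $y_i\in\T^2$
be the nearest point. Since $\sum|B(\alpha)|<\infty$,
\[
 F_n(z)=b_k(y_1,\dots,y_{k-1},z^{n^k})+o(1)
\]
uniformly in $z$. This proves the claim, and it follows that
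$\varrho(F_n)\le t+Cd+o(1)$.

We shall use two equidistribution facts, both checked on characters. As
$n\to\infty$, $\iota_*(d\zeta)$ tends to Haar measure on $(\T^2)^N$. Also,
for $e\in\T^2$, the points $(\omega^n,\dots,\omega^{n^{k-1}})$ with
$\omega^{n^k}=e$ become equidistributed in $(\T^2)^{k-1}$.

\subsection{The new bundles}
Let $\cK\ge0$ be the product Fej\'er kernel of degree $D$ on $\T^2$.
Define
\[
 V_k(u_1,\dots,u_{k-1})=\frac1{\pi_k}\,
 \mathbb E\Big[1_{A_k}\prod_{i<k}\cK(y_i\bar u_i)\Big],\qquad
 W_k(\zeta)=V_k(\zeta^n,\dots,\zeta^{n^{k-1}}).
\]
These are nonnegative trigonometric polynomials. For large $n$, $W_k$ has
mean one and degree $O(n^{k-1})$, and it is bounded independently of $n$.

Let $\varphi\in\cB_j$ have port $e$. By (ii) we may write
$\varphi=e\exp(-\beta)$, where $\beta(0)=0$ and both components of
$\beta$ have positive real part on $\HH$ and imaginary boundary values.
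For $1\le k\le N$ and $\omega^{n^k}=e$, put
\[
 \varphi_{k,\omega}=\omega\exp(-\beta/n^k),\qquad
 v_{k,\omega}=\frac{\pi_kW_k(\omega)}{S\,n^{2k}}.
\]
Then $\varphi_{k,\omega}$ is a lead with port $\omega$, and for each
$\varphi$ we have $\sum_{k,\omega}v_{k,\omega}=1$.

Call $(k,\omega)$ \emph{good} if $|b_{k-1}(\iota(\omega))-c|\le3d/2$ and
$\omega$ shares neither coordinate with an $n^i$-th root of a port of
$\cB_1,\dots,\cB_J$ for any $i<k$. The second condition discards weight
$O(1/n)$. On $A_k$ we have $|b_{k-1}-c|\le d$. Hence, for large $D$, the
Haar integral of $V_k$ over $\{|b_{k-1}-c|\ge3d/2\}$ is less than
$\epsilon_1/2$. By equidistribution, for large $n$,
\begin{equation}\label{eq:bad}
 \sum_{(k,\omega)\text{ not good}}v_{k,\omega}\le\epsilon_1
 \qquad\text{for each }\varphi.
\end{equation}

Let $\cB_j'$ consist of the leads $\varphi_{k,\omega}$ with
$\varphi\in\cB_j$, $(k,\omega)$ good and $v_{k,\omega}>0$. Give them
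weights proportional to $w_\varphi v_{k,\omega}$. These bundles are
independent. For equal $k$ this follows from the independence of the
$\cB_j$, and for different $k$ from the definition of good.

\begin{lemma}\label{lem:new}
For large $n$ there is a polynomial map $F'$ with $F'(\cD)\subset Y_{t'}$
and $\cE(F',c_j,\cB_j')\le C\delta$ for $1\le j\le J$, such that
$F'-b_N\circ\iota=o(1)$ in $C^1(\T^2)$.
\end{lemma}

\begin{proof}
Let $(k,\omega)$ be good, with $\varphi\in\cB_j$, and let $y$ denote
$\iota(\varphi_{k,\omega}(i\tau))$. Then $y_k=\varphi(i\tau)$. If
$|\beta(i\tau)|\le\sqrt n$, then $y_l=\omega^{n^l}+O(n^{-1/2})$ for
$l<k$, so that $|b_{k-1}(y)-c|\le2d$ for large $n$. By \eqref{eq:active},
\begin{equation}\label{eq:along}
 |b_N(\iota(\varphi_{k,\omega}(i\tau)))-c_j|\le C|F(\varphi(i\tau))-c_j|
 \qquad\text{if }|\beta(i\tau)|\le\sqrt n.
\end{equation}
Taking $\tau=0$ in \eqref{eq:active} also shows that
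$b_k(\iota(\omega))=b_N(\iota(\omega))=c_j$.

Distinct ports of the new bundles are at distance at least
$\kappa n^{-N}$, with $\kappa>0$ independent of $n$. For equal $k$ this
is clear. Suppose $(k,\omega)$ and $(k',\omega')$ are good and $k<k'$.
If $|\omega-\omega'|<\kappa n^{-k}$ with $\kappa$ small, then
$b_k(\iota(\omega'))$ is within $\sigma/2$ of $c_j$. It then equals
$b_{k'-1}(\iota(\omega'))$, contrary to the goodness of $(k',\omega')$.

For each new port $\omega$ consider the polynomial
\[
 \Big(\frac{(1+\bar\omega_1z_1)(1+\bar\omega_2z_2)}4\Big)^{n^{2N+1}}.
\]
It is $1$ at $\omega$ and exponentially small in $n$ at each of the
$O(n^{2N})$ other new ports. By \eqref{eq:approx}, we can add to $F_n$ a
combination of these polynomials, with coefficients $O(n^{-q})$ for every
$q$, to obtain $F'$ equal to $c_j$ at the ports of $\cB_j'$. For large
$n$, $F'(\cD)\subset Y_{t'}$.

The difference $F'-b_N\circ\iota$ is $o(1)$ in $C^1(\T^2)$ and vanishes
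at the new ports. At $\varphi_{k,\omega}(i\tau)$ it is therefore at most
$o(1)\min(1,|\beta(i\tau)|)$, and so it contributes $o(1)$ to the energy.
The set $\{|\beta(i\tau)|>\sqrt n\}$ has $d\tau/\tau^2$-measure $o(1)$.
With \eqref{eq:along} and \eqref{eq:bad} this gives
$\cE(F',c_j,\cB_j')\le C\,\cE(F,c_j,\cB_j)+o(1)$.
\end{proof}

\subsection{Compressing a solution}
By \eqref{eq:delta} and Lemma \ref{lem:new}, Theorem \ref{thm:gluing}
applies to $F'$ and the bundles $\cB_j'$. Dilating the resulting solution
slightly, we obtain $G'\in\cO$ with
\begin{equation}\label{eq:Gprime}
 |G'|\le M+\epsilon_1,\quad |G'\cdot(F'-p)-1|\le\epsilon_1\ \text{ on }\cD,
 \qquad Q(G',\cB_j')\le2\epsilon_1.
\end{equation}
Although $G'$ depends on $n$, every error term below is uniform over maps
bounded by $M+1$.

For $0\le k\le N$ define
\[
 \cG_k(y_1,\dots,y_k)=\int G'(\zeta)\prod_{i\le k}
 \cK(y_i\bar\zeta^{\,n^i})\,d\zeta.
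\]
For large $n$ the product is a probability density, so
$|\cG_k|\le M+\epsilon_1$. The coefficient of $y^\alpha$ in $\cG_k$ is a
multiple of $\widehat{G'}(\gamma(\alpha))$, and it vanishes unless
$\|\alpha\|_\infty\le D$. It also vanishes if the last nonzero $\alpha_i$
has a negative entry, because $\gamma(\alpha)$ then has one. Thus $\cG_k$
is a holomorphic polynomial in $y_k$, equal to $\cG_{k-1}$ at $y_k=0$. In
particular $(\cG_k)$ is a martingale when the $y_i$ are independent with
law $\nu$.

By \eqref{eq:Gprime} and Lemma \ref{lem:new}, for $y\in(\T^2)^N$,
\[
 |\cG_N\cdot(b_N-p)-1|\le\epsilon_1+o(1)
 +C\int|b_N(y)-b_N(\iota(\zeta))|\prod_{i\le N}
 \cK(y_i\bar\zeta^{\,n^i})\,d\zeta.
\]
As $n\to\infty$ the integral tends, uniformly in $y$, to
$\int|b_N(y)-b_N(u)|\prod\cK(y_i\bar u_i)\,du$. This is uniformly small
when $D$ is large. So the left side is at most $2\epsilon_1$. Applying
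the maximum principle in $y_N,y_{N-1},\dots$ in turn gives
\begin{equation}\label{eq:bezout}
 |\cG_k\cdot(b_k-p)-1|\le2\epsilon_1
 \qquad(y_1,\dots,y_{k-1}\in\T^2,\ y_k\in\cD).
\end{equation}

Now define
\[
 G(y)=\frac1S\sum_{k=1}^N\mathbb E\big[1_{A_k}\,
 \cG_k(y_1,\dots,y_{k-1},y)\big].
\]
This is an average of polynomial maps bounded by $M+\epsilon_1$. By
\eqref{eq:active} and \eqref{eq:bezout},
$|G\cdot(F-p)-1|\le2\epsilon_1+Cd$. Jensen's inequality, the
orthogonality of martingale differences, and \eqref{eq:S} give
\[
 \int|G-G(0)|^2d\nu\le\frac1S\sum_k\mathbb E|\cG_k-\cG_{k-1}|^2
 \le\frac{(M+1)^2}S\le\frac{Cm}\Lambda.
\]

It remains to estimate the dispersions. On $\T^2$ put
\[
 G^\sharp(y)=\sum_k\frac{\pi_k}{S\,n^{2k}}
 \sum_{z^{n^k}=y}G'(z)W_k(z).
\]
The definitions show that $G=\cK*G^\sharp$. The inner sum retains only
those frequencies of $G'W_k$ that are divisible by $n^k$. Their entries
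are nonnegative, since $\deg W_k<n^k$. So $G^\sharp\in A(\D^2)$, and
$|G^\sharp|\le M+1$. Reading $W_k$ as a Laurent polynomial, the same
formula holds at points of $\D^2$ with nonzero coordinates.

For large $D$, $|G-G^\sharp|\le\epsilon_1$ at the finitely many tips of
$\cB_1,\dots,\cB_J$. The $n^k$-th roots of $x_\varphi$ are the points
$\varphi_{k,\omega}(1)$, and
$W_k(\varphi_{k,\omega}(1))=W_k(\omega)+O(1/n)$. Hence, for large $n$,
\[
 \Big|G(x_\varphi)-\sum_{k,\omega}v_{k,\omega}\,
 G'(\varphi_{k,\omega}(1))\Big|\le2\epsilon_1.
\]
Let $a$ attain the minimum in $Q(G',\cB_j')$, so that $|a|\le M+1$.
Convexity, \eqref{eq:bad} and \eqref{eq:Gprime} yield
\[
 Q(G,\cB_j)\le\sum_{\varphi\in\cB_j}w_\varphi|G(x_\varphi)-a|^2
 \le2Q(G',\cB_j')+C\epsilon_1\le C\epsilon_1.
\]
This proves Proposition \ref{prop:martingale}.\qed

\section{Proof of Theorem \ref{thm:gluing}}\label{sec:gluing}

We use induction on the number of bundles. With no bundles the statement
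follows from (U$_M$). Assume it for $J$ bundles, and let $c_0,\dots,c_J$,
$t$ and $\epsilon$ be given. Take $\delta$ from Proposition
\ref{prop:martingale}, with a small $\epsilon'\in(0,\frac12)$ in place of
$\epsilon$.

Let $F$ and $\cB_0,\dots,\cB_J$ satisfy the hypotheses of the theorem for
this $\delta$. Apply Proposition \ref{prop:measure} with some $K$ and
$\eta$. Then change variables by a product of disc automorphisms that
takes $o$ to $0$. This preserves leads, independence, energies and
dispersions, and it turns items (i)--(iii) of Proposition
\ref{prop:measure} into the hypotheses of Proposition
\ref{prop:martingale}.

Apply that proposition, return to the original variables, and use item
(iv) of Proposition \ref{prop:measure}. We obtain $\hat G\in\cO$ with
$|\hat G|\le M+\epsilon'$ and
\[
 |\hat G\cdot(\hat F-p)-1|\le\epsilon',\qquad
 Q(\hat G,\cB_0)\le\epsilon',\qquad
 Q(\hat G,\hat\cB_j)\le\epsilon'\quad(j\ge1).
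\]
Let $K$ exhaust $\D^2$ and $\eta\to0$. A normal limit $G_0$ of the maps
$\hat G$ satisfies the same inequalities with $F$ and $\cB_j$ in place of
$\hat F$ and $\hat\cB_j$. Then $G=G_0/(G_0\cdot(F-p))$ is a solution for
$F$, and $|G-G_0|\le2(M+1)\epsilon'$. So $G$ has the required properties
if $\epsilon'$ is small enough in terms of $\epsilon$ and $M$.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Assume (U$_M$) until further notice. Let
$\Sigma=\{u\in\C:|\operatorname{Im}u|<\pi\}$.

\begin{lemma}\label{lem:strip}
Let $f:\Sigma\to Y_{3/2}$ be holomorphic and let $\cT\subset\R$ be finite.
There is a holomorphic $g:\Sigma\to\C^2$ with $|g|\le M$ and
$g\cdot(f-p)=1$, such that $g(u)=g(u')$ whenever $u,u'\in\cT$ and
$f(u)=f(u')$.
\end{lemma}

\begin{proof}
Identify $\D^2$ with $\HH^2$ and let $F(s_1,s_2)=f(\log s_2-\log s_1)$.
For $u\in\cT$, $F$ equals $f(u)$ on the curve
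$\xi\mapsto(e^{-u/2}\xi,e^{u/2}\xi)$, $\xi\in\HH$. Choose $\theta_u>0$ so
that the numbers $e^{-u/2}\theta_u$ are distinct, and so are the numbers
$e^{u/2}\theta_u$. Reparametrize each curve by the automorphism of $\HH$
that fixes $1$ and sends $0$ to $i\theta_u$. This gives a lead with tip
$(e^{-u/2},e^{u/2})$. Group these leads according to the value $f(u)$,
with equal weights in each group. The resulting bundles are independent.

The map $F$ extends holomorphically across each port. It also extends
continuously to every boundary point of these curves other than
$\xi=0,\infty$. In the coordinates of $\D^2$, take $F(rz)$ and restore
the values at the ports. For $r$ near $1$ this map lies in $\cO$ and sends
$\cD$ into $Y_{7/4}$. By Remark \ref{rem:limits}, its energies tend to
zero as $r\to1$.

Apply Theorem \ref{thm:gluing} with $\epsilon\to0$ and pass to a normal
limit. We get a solution $G$ for $F$, bounded by $M$, that is constant on
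the tips of each bundle. Put $g(u)=G(e^{-u/2},e^{u/2})$ for $u\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem:family}
Let $(f_l)$ be any family of holomorphic maps $\Sigma\to Y_1$. There are
holomorphic $g_l:\Sigma\to\C^2$, bounded by $M$, such that for all real
$u,u'$ and all $l,l'$,
\[
 g_l(u)\cdot(f_l(u)-p)=1,\qquad
 f_l(u)=f_{l'}(u')\ \Longrightarrow\ g_l(u)=g_{l'}(u').
\]
\end{lemma}

\begin{proof}
By the theorems of Montel and Tychonoff, it suffices to treat finitely
many indices $l=1,\dots,q$, and points $u,u'$ in a finite set $\cT$. Fix
bounded holomorphic functions $e_\tau$ on $\Sigma$ with
$e_\tau(\tau')=\delta_{\tau\tau'}$ for $\tau,\tau'\in\cT$. Let
\[
 f(u)=\sum_{l=1}^qe^{-\kappa(u-lR)^2}
 \Big(f_l+\sum_{\tau\in\cT}a_{l\tau}e_\tau\Big)(u-lR).
\]
The conditions $f(\tau+lR)=f_l(\tau)$ form a linear system for the
vectors $a_{l\tau}$. If $\kappa>0$ is small and then $R$ is large, its
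matrix is close to the identity and its right side is close to zero. So
it has a small solution.

At each point of $\Sigma$, all but one of the $q$ terms are small, and
$|e^{-\kappa u^2}|\le e^{\kappa\pi^2}$. Thus $f(\Sigma)\subset Y_{3/2}$.
Apply Lemma \ref{lem:strip} to $f$ and $\bigcup_l(\cT+lR)$, and put
$g_l(u)=g(u+lR)$.
\end{proof}

Fix an integer $\ell\ge2$ and put $r=9^{-\ell}$. Call
$(a,b)\in\mathbb Z^2$ a \emph{direction} if
$\{|a|,|b|\}=\{\ell,\ell-1\}$. The function
$\zeta=\exp(iu\log9/\pi)$ maps $\Sigma$ onto the annulus
$\frac19<|\zeta|<9$. For each direction and each $\theta\in\T^2$, the map
\[
 u\mapsto r(\theta_1\zeta^a,\theta_2\zeta^b)
\]
sends $\Sigma$ into $Y_1$.

Apply Lemma \ref{lem:family} to all of these maps. The values of the
$g_l$ on $\R$ define a single function $G=(G^1,G^2):\T^2\to\C^2$ with
\begin{equation}\label{eq:torus}
 G(\theta)\cdot(r\theta-p)=1.
\end{equation}
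For each $\theta$ and each direction,
$\zeta\mapsto G(\theta_1\zeta^a,\theta_2\zeta^b)$ extends from $\T$ to a
holomorphic function on the annulus, bounded by $M$. In particular $G$ is
uniformly Lipschitz along two independent directions, so it is
continuous.

Cauchy's estimates on the annulus, integrated in $\theta$, give
$|\hat G(j,k)|\le M9^{-|aj+bk|}$. Choosing the best direction,
\begin{equation}\label{eq:coeff}
 |\hat G(j,k)|\le M\,r^{|j|+|k|}\,9^{\min(|j|,|k|)}
 \qquad(j,k\in\mathbb Z).
\end{equation}
Let $\ell\to\infty$ along a subsequence for which
$A_{jk}=\lim r^{-j-k}\hat G(j,k)$ exists for all $j,k\ge0$. Then
$|A_{jk}|\le M3^{j+k}$, so $A(x)=\sum A_{jk}x_1^jx_2^k$ converges for
$|x_1|,|x_2|<\frac13$. By \eqref{eq:torus},
\[
 r\hat G^1(j-1,k)+r\hat G^2(j,k-1)-p\cdot\hat G(j,k)
 =\delta_{j0}\delta_{k0}.
\]
For $j,k\ge0$, divide by $r^{j+k}$ and take the limit. By
\eqref{eq:coeff}, the terms with an index $-1$ are $O(r^2)$ after the
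division, and they disappear. What remains says that $A(x)\cdot(x-p)=1$.
At $x=p=(\frac14,\frac14)$ this is absurd.

So (U$_M$) is false for every $M$. By Lemma \ref{lem:uniform}, some
holomorphic $F:\D^2\to Y_{11/5}$ has no bounded solution. Put
$f_i=F_i-\frac14$. At each point $\min_i|F_i|<\frac{11}{45}$, whence
$|f_1|+|f_2|\ge\frac14-\frac{11}{45}=\frac1{180}$.\qed

\section{Details on the Cutoffs}

\begin{lemma}\label{lem:peak}
For each nonempty finite $E\subset\T^2$ there is a $P\in\cO$ with $P=1$
on $E$ and $|P|<1$ on $\cD\setminus E$.
\end{lemma}

\begin{proof}
Let $u_e=2-\bar e_1z_1-\bar e_2z_2$ and $u=\sum_{e\in E}1/u_e$. Then
$\re u>0$ on $\cD\setminus E$, and we take $P=u/(1+u)$. Multiplying the
numerator and the denominator by $u_e$ shows that $P$ is holomorphic near
$e$, with $P(e)=1$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
For each finite $Z\subset\T$ there are functions $\lambda_n$, holomorphic
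near $\overline\D$ and vanishing to order at least two on $Z$, such that
\begin{itemize}
\item[(i)] $\sup_{\overline\D}\operatorname{dist}(\lambda_n,[0,1])\to0$;
and
\item[(ii)] each point of $\overline\D\setminus Z$ has a neighborhood in
$\C$ on which the $\lambda_n$ are eventually holomorphic and tend
uniformly to $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta_n$ map $\D$ conformally onto the interior of the ellipse with
major axis $[0,1]$ and minor axis of length $1/n$, $n\ge2$. Normalize it
to be real and increasing on $(-1,1)$. It extends holomorphically across
$\T$, with $\Theta_n(-1)=0$ and $\Theta_n(1)=1$.

As $s\uparrow1$, $(s-z)/(1-sz)\to1$ locally uniformly on
$\C\setminus\{1\}$. Choose $s$ so close to $1$ that
$\theta_n(z)=\Theta_n((s-z)/(1-sz))$ is holomorphic and within $1/n$ of
$1$ on $\{|z|\le2,\ |z-1|\ge1/n\}$. Since $\theta_n(1)=0$, the functions
$\lambda_n(z)=\prod_{\zeta\in Z}\theta_n(\bar\zeta z)^2$ have the stated
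properties.
\end{proof}

\section{Details on the Curve}

Let $h_1,h_2$ be as in \eqref{eq:h}, and recall that
$\Gamma_T=\{z\in\D^2:h_1h_2=T^2\}$.

\begin{lemma}\label{lem:curve}
For large $T$:
\begin{itemize}
\item[(i)] $\Gamma_T$ is connected, and its closure is a compact bordered
Riemann surface with boundary in $\T^2$;
\item[(ii)] each $(\zeta_1,\zeta_2)\in Z_1\times Z_2$ is the limit, as
$T\to\infty$, of points $o\in\Gamma_T$ with $h_1(o_1)=h_2(o_2)=T$; and
\item[(iii)] if $\varphi$ is a lead with port in $Z_1\times Z_2$, there
are $b>0$ and $\xi=(b+o(1))/T$ with $\varphi(\xi)\in\Gamma_T$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $h_i$ is the Cayley transform of a finite Blaschke product. So it
maps $\D$ properly onto $\HH$ and, as a map to the sphere, is unramified
on $\T$. In particular $1/h_i$ is a local coordinate at each point of
$Z_i$. For large $T$, the set $\{z\in\D:|h_i|\ge T\}$ therefore consists
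of small disjoint half-discs in these coordinates, one at each point of
$Z_i$. Each is mapped bijectively onto $\{u\in\HH:|u|\ge T\}$, and the
set $U_i=\{z\in\D:|h_i|\le T\}$ is connected. This proves (ii).

The map $u\mapsto T^2/u$ preserves $\HH$ and its boundary. So one
coordinate of a point of $\Gamma_T$ tends to $\T$ only if the other does.
At each point of $\Gamma_T$ some $|h_i|\ge T$, and there $h_i'\ne0$. At
boundary points both $h_i$ are unramified. Hence $\overline{\Gamma_T}$ is
a smooth bordered surface with boundary in $\T^2$.

The part of $\Gamma_T$ with $z_1\in U_1$ is a union of connected graphs
over $U_1$, one for each $\zeta_2\in Z_2$. The part with $z_2\in U_2$ is
likewise a union of graphs, one for each $\zeta_1\in Z_1$. Together these
graphs cover $\Gamma_T$. The graphs belonging to $\zeta_1$ and $\zeta_2$
share the point $o$ of (ii). So $\Gamma_T$ is connected.

Finally, $h_i\circ\varphi_i$ has positive real part on $\HH$ and a pole
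at $0$. The pole must be simple, with residue $\rho_i>0$. Near $0$ the
equation $\varphi(\xi)\in\Gamma_T$ thus reads
$\xi^2(1+O(\xi))=\rho_1\rho_2/T^2$. It has a root
$\xi=(\sqrt{\rho_1\rho_2}+o(1))/T$, which proves (iii).
\end{proof}

\end{document}
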